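\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\tO}{\widetilde O}
\newcommand{\T}{^{\top}}
\newcommand{\del}{\partial}
\newcommand{\dtv}{d_{\rm TV}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\diag}{diag}

\title{Sharp convergence rates of discretized Riemannian Hamiltonian Monte Carlo, and polytope sampling in $\tO(n)$ steps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Kook, Lee, Shen and Vempala proved that Riemannian Hamiltonian Monte Carlo (RHMC), discretized by the implicit midpoint method (IMM) or the generalized Leapfrog method (LM), samples from $e^{-\alpha\T x}$ on a polytope with $m$ constraints in $\R^n$ in $\tO(mn^3)$ steps from a warm start. We determine the worst-case mixing times of both chains up to logarithmic factors: they are $mn^{1/3}$ for IMM and $mn^{2/3}$ for LM. We then show that RHMC with the Lewis-weight metric and a Taylor integrator needs only $\tO(n)$ iterations, each with $\tO(mn^{\omega-1})$ arithmetic operations. The best earlier iteration bounds we know of are $\tO(m)$ for the uniform distribution and $\tO(n^2)$ for exponential distributions. None of our bounds depends on $\alpha$ or on the conditioning of the polytope.
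\end{abstract}

\section{Introduction}

Sampling from a polytope is a basic step in volume computation and in the study of metabolic networks. The polytopes that arise are often badly conditioned, so one wants bounds that involve only the dimension $n$ and the number $m$ of constraints.

\paragraph{Non-Euclidean samplers}
RHMC \cite{GC} adapts to the domain by following Hamiltonian curves of a local metric. In practice the curves are computed by an implicit second-order integrator, and a Metropolis filter removes the bias \cite{KLSV22}. Kook, Lee, Shen and Vempala \cite{KLSV} gave the first mixing bound for this algorithm, $\tO(mn^3)$ for both IMM and LM. They observed that their step size, about $n^{-3/2}$, is much smaller than what works in practice.

\paragraph{Contribution}
We show that the right step size is about $n^{-1/6}$ for IMM and $n^{-1/3}$ for LM, and we prove matching upper and lower bounds on the mixing times. The two integrators have the same order, but IMM is polynomially faster in the worst case.

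The lower bounds show that further progress requires changing the algorithm. We prove a spectral gap for ideal RHMC with a random integration time, for every smooth log-concave target, using only first derivatives of the metric. For the Lewis-weight metric the gap is $\widetilde\Omega(1/n)$. For exponential targets we show that one Taylor polynomial of logarithmic degree simulates an entire iteration. This gives a sampler with $\tO(n)$ iterations.

\subsection{Prior work}
With the logarithmic barrier, the Dikin walk mixes from a warm start in $\tO(mn)$ steps \cite{KN}. For ideal RHMC the known bounds are $\tO(mn^{2/3})$ for uniform targets \cite{LV18} and $\tO(mn^{7/6})$ for exponential targets \cite{KLSV}. Gatmiry, Kelner and Vempala \cite{GKV} used Lewis weights to obtain $\tO(m^{1/3}n^{4/3})$ for ideal RHMC. Weighted Dikin walks were recently shown to mix in $\tO(n^2)$ steps \cite{CK,Lu}. Gu, Shi, Tian and Yang \cite{GSTY} sample the uniform distribution by a proximal method in $\tO(m)$ iterations of cost $O(mn^{\omega-1})$, where $\omega$ is the matrix multiplication exponent. Our $\tO(n)$ bound improves on theirs when $m\gg n$. They do not need a warm start, whereas we assume one, as \cite{KLSV} does.

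The exponents $1/3$ and $1/4$ below are familiar from Euclidean product measures \cite{RR,BPRSS}. See \cite{CGJ} for non-asymptotic Euclidean bounds under a Frobenius-norm smoothness condition. Brofos and Lederman \cite{BL} found experimentally that a midpoint integrator conserves energy better than LM.

\section{RHMC with numerical integrators}

\subsection{Basics of RHMC}
Let $\M=\{x\in\R^n:Ax>b\}$ be nonempty and bounded, where $A\in\R^{m\times n}$ has no zero row. For a target $\pi\propto e^{-f}$ on $\M$ and a smooth metric $g$, let
\[
H=H_1+H_2,\qquad H_1(x)=f(x)+\tfrac12\log\det g(x),\qquad H_2(x,v)=\tfrac12v\T g(x)^{-1}v.
\]
Under the probability measure $\mu\propto e^{-H}$ we have $x\sim\pi$ and $v\sim\N(0,g(x))$. The flow $F_t$ of $\dot x=\del_vH$, $\dot v=-\del_xH$ preserves $\mu$. Its generator is $\LL F=\{F,H\}$, where $\{F,G\}=\del_xF\cdot\del_vG-\del_vF\cdot\del_xG$. An iteration of \emph{ideal RHMC} draws $v$ and moves to the position $x_t$ of $F_t(x,v)$. All our chains are lazy. Outside Theorem~\ref{ideal} and its proof, $f(x)=\alpha\T x$.

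\subsection{Notation and setting}
Products, quotients and functions of vectors in $\R^m$ are taken entrywise. Put $A_x=\Diag(Ax-b)^{-1}A$. We use two metrics.
\begin{itemize}
\item The \emph{log-barrier metric} is $g=A_x\T A_x$.
\item The \emph{Lewis metric} is $g=A_x\T W^\gamma A_x$, where $p=4+2\log m$, $\gamma=1-2/p$ and $W=\Diag(w)$. The Lewis weights $w$ form the unique positive vector that equals the vector of leverage scores of $W^{\gamma/2}A_x$. They are smooth in $x$ \cite{LS19}.
\end{itemize}
Write $\|\eta\|_x^2=\eta\T g(x)\eta$. As in \cite{LLV}, $g$ is \emph{$\bar\nu$-symmetric} if $\|A_x\eta\|_\infty\le\|\eta\|_x\le\sqrt{\bar\nu}\|A_x\eta\|_\infty$.

A direction $(\eta,\eta')$ in phase space has squared length $\|\eta\|_x^2+\|\eta'\|_{g^{-1}}^2$. We write $\del F$ for the derivative in a unit direction, and a norm of $\del F$ includes the supremum over such directions. Everything is affine invariant, so at a given point we often take coordinates with $g(x)=I$.

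The initial law $\pi_0$ is $\Lambda$-warm, meaning $\pi_0\le\Lambda\pi$. The law after $T$ iterations is $\pi_T$, and $0<\varepsilon<1/2$. The letters $c,C$ and the symbol $\lesssim$ refer to absolute constants. The \emph{isoperimetry} $\psi$ is the largest number in $(0,1]$ such that
\begin{equation}\label{iso}
\pi(S_3)\ge\psi\,d_g(S_1,S_2)\,\pi(S_1)\pi(S_2)
\end{equation}
for all measurable partitions of $\M$, where $d_g$ is the Riemannian distance.

\subsection{Discretized RHMC}
Let $h$ be the step size and $\tau=h/2$. With the log-barrier metric, the two integrators of \cite{KLSV} map $(x,v)$ to $(y,v')$ by solving
\begin{align*}
\text{IMM:}\quad&x=\bar x-\tau g(\bar x)^{-1}\bar v,&&v=\bar v+\tau\del_xH_2(\bar x,\bar v)+\tau\nabla H_1(x),\\
&y=\bar x+\tau g(\bar x)^{-1}\bar v,&&v'=\bar v-\tau\del_xH_2(\bar x,\bar v)-\tau\nabla H_1(y);\\
\text{LM:}\quad&y=x+\tau\big(g(x)^{-1}+g(y)^{-1}\big)\bar v,&&v=\bar v+\tau\del_xH(x,\bar v),\quad v'=\bar v-\tau\del_xH(y,\bar v).
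\end{align*}
As in \cite{KLSV}, we count steps and regard these equations as solved exactly. They may have several solutions or none, so we specify the nearby one.

Put $\xi(x,v)=A_xg(x)^{-1}v$. The \emph{nodes} of a step are $(\bar x,\bar v)$ for IMM, and $(x,\bar v),(y,\bar v)$ for LM. A step is \emph{local} if $\|\tau\xi\|_\infty<1/40$ at its nodes. There is at most one local step from any point (Section~\ref{local}). The local step is symplectic \cite{HLW}, and its inverse is the local step of size $-h$. Its energy error is $\Delta=H(y,v')-H(x,v)$, with $\Delta=+\infty$ if there is no local step. A change of variables gives the familiar bound
\begin{equation}\label{exp}
\E_\mu e^{-\Delta}\le1.
\end{equation}
An iteration of \emph{discretized RHMC} draws $v$, takes $N$ local steps, and applies the Metropolis filter to the total energy error. It rejects if one of the steps does not exist. Locality is invariant under time reversal, so the chain is reversible with respect to $\pi$. The algorithm of \cite{KLSV} has $N=1$.

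An iteration of \emph{Taylor RHMC} of order $K$ uses the Lewis metric and has two parts.
\begin{enumerate}
\item With probability $1/2$, put $y=x$. Otherwise draw $v\sim\N(0,g(x))$ and a uniform $t\in[0,h]$, and let $y=\hat x_t$, the degree-$K$ Taylor polynomial of $x_t$ at time $0$. If $\hat x_t\notin\M$, put $y=x$.
\item From $y$, take one Metropolis step for $\pi$ with proposal $\N(y,e^{-K/3}(A_y\T A_y)^{-1})$.
\end{enumerate}
The second part is a very short Dikin step. Its purpose is to turn a small error in position into a small error in total variation.

\section{Our results}

Put $n_*=\sqrt n$ for IMM and $n_*=n$ for LM.

\begin{thm}\label{upper}
Let $0<h\le1$ and $L=\log\frac{10m\Lambda}{\varepsilon h}$. If $Nh\le L^{-C}$ and $Nh^3n_*\le L^{-C}$, then discretized RHMC has $\dtv(\pi_T,\pi)\le\varepsilon$ for some
\[
T=O\Big((Nh\psi)^{-2}\log\frac\Lambda\varepsilon\Big)=O\Big(\frac m{(Nh)^2}\log\frac\Lambda\varepsilon\Big).
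\]
\end{thm}

Taking $h=\widetilde\Theta(n_*^{-1/3})$ and $N=1$, or $h=\widetilde\Theta(n_*^{-1/2})$ and $N=\widetilde\Theta(1/h)$, gives the following.

\begin{cor}
With $N=1$, the mixing time is $\tO(mn^{1/3})$ for IMM and $\tO(mn^{2/3})$ for LM. With a suitable $N$, the total number of integrator steps is $\tO(mn^{1/4})$ for IMM and $\tO(mn^{1/2})$ for LM.
\end{cor}

For $N=1$, no step size does better.

\begin{thm}\label{lower}
Let $n\ge C$ and $4n\le m\le e^{cn}$. There are a polytope in $\R^n$ given by $m$ inequalities, a vector $\alpha$ and a $2$-warm start such that, for $N=1$ and every $h>0$, we have $\dtv(\pi_T,\pi)\ge1/12$ whenever
\[
T\le mn^{1/3}/\log^Cm\quad\text{(IMM)},\qquad T\le mn^{2/3}/\log^Cm\quad\text{(LM)}.
\]
\end{thm}

The instance has repeated inequalities, to which the logarithmic barrier is sensitive. Taylor RHMC avoids both the factor $m$ and the small step size.

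\begin{thm}\label{taylor}
There are absolute constants $C_1,C_2$ such that Taylor RHMC with $K=\lceil C_2\log(m\Lambda/\varepsilon)\rceil$ and $h=K^{-C_1}$ has $\dtv(\pi_T,\pi)\le\varepsilon$ for some $T=nK^{O(1)}$. The same guarantee holds for an implementation with $mn^{\omega-1}K^{O(1)}$ operations per iteration.
\end{thm}

Operations are counted in real arithmetic, with elementary functions and scalar Gaussian and uniform samples at unit cost. Theorem~\ref{taylor} rests on a general result for ideal RHMC.

\begin{thm}\label{ideal}
Let $f$ be smooth and convex on $\M$, and let $g$ be $\bar\nu$-symmetric. Suppose that $\kappa\ge1$ and that at each $x$, in coordinates with $g(x)=I$,
\begin{equation}\label{ssc}
\|Dg[\eta]\|_F\le\kappa\|\eta\|_2,\qquad\sum_{k=1}^n\|Dg[e_k]\eta\|_2^2\le\kappa^2\|\eta\|_2^2\qquad\text{for all }\eta.
\end{equation}
For $h\le1/\kappa$, ideal RHMC with integration time uniform in $[0,h]$ has spectral gap $\Omega(h^2/\bar\nu)$. This gives a gap $\Omega(1/m)$ for the log-barrier metric and $\Omega(1/(n\log^4m))$ for the Lewis metric.
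\end{thm}

The first condition in \eqref{ssc} is strong self-concordance \cite{LLV}. For Hessian metrics the two conditions coincide.

\section{Technical overview}

\subsection{Isoperimetry}
At every point $z$ of a segment $[x,y]$, the quantity $\|A_z(y-x)\|_\infty$ is at most the cross-ratio distance between $x$ and $y$. Lemma~\ref{facts}(a) therefore gives $\psi\ge\bar\nu^{-1/2}$. The log-barrier metric has $\bar\nu=m$.

\subsection{One-step coupling}
The proof in \cite{KLSV} compares the discretized proposal with the ideal one in total variation. We compare two discretized proposals directly. Their Jacobians are close in Frobenius norm, and Gaussian integration by parts cancels the remaining trace term. This part of the argument allows trajectories of inverse polylogarithmic length.

\subsection{Analysis of numerical integrators}
The main difficulty is that the acceleration contains orthogonal projections of bounded vectors, and these can have entries of size $\sqrt n$. An integration by parts in phase space shows that, in equilibrium, the large entries cancel against the force $\alpha$. The midpoint method respects this cancellation. The half-steps of LM do not, which accounts for the different exponents. Applying the same integration by parts to higher derivatives controls the Taylor series of the whole curve.

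\section{Convergence rate of ideal RHMC}\label{secideal}

We prove Theorem~\ref{ideal} by testing against the solution of an elliptic equation. This idea comes from hypocoercivity \cite{DMS,CLW}. Eberle and L\"orler \cite{EL} use it on manifolds under a lower curvature bound. In place of curvature we use the Euclidean convexity of $f$.

Since $g$ is $\bar\nu$-symmetric, the logarithms of the slacks are $1$-Lipschitz, so $(\M,g)$ is complete. Also $H_1$ is bounded below, so Hamiltonian curves have bounded speed and exist for all time. For a function $u$ on $\M$ put
\[
X=g^{-1}\nabla u,\qquad\G u=\operatorname{div}X-\nabla f\cdot X,\qquad\mathcal D(u)=\E\|X\|_x^2=-\langle u,\G u\rangle.
\]
Unmarked norms and inner products in this section are those of $L^2(\mu)$.

\begin{lem}\label{second}
For $u\in C_c^\infty(\M)$ we have $\E[\LL^2u\,|\,x]=\G u$ and $\|\LL^2u\|^2\le5\|\G u\|^2+5\kappa^2\mathcal D(u)$.
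\end{lem}
\begin{proof}
We have $\LL u=v\T X$. At a point with $g(x)=I$, let $S$ and $Z$ be the symmetric and antisymmetric parts of $DX$. Then
\[
\LL^2u=v\T\big(S+\tfrac12Dg[X]\big)v-\tfrac12\tr Dg[X]-\nabla f\cdot X.
\]
Its conditional mean is $\G u$. Its conditional variance is $2\|S+\frac12Dg[X]\|_F^2\le4\|S\|_F^2+\kappa^2\|X\|_2^2$. Since $DX[\eta]=\nabla^2u\,\eta-Dg[\eta]X$, the second condition in \eqref{ssc} gives $\|Z\|_F\le\kappa\|X\|_2$. Two Euclidean integrations by parts give
\[
\|\G u\|^2=\E\big[\tr\big((DX)^2\big)+X\T\nabla^2f\,X\big]\ge\E\big[\|S\|_F^2-\|Z\|_F^2\big].
\]
Thus $\E\|S\|_F^2\le\|\G u\|^2+\kappa^2\mathcal D(u)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ideal}]
Let $\varphi\in L^2(\pi)$ have mean zero. Put $r(t)=\|\varphi(x_t)-\varphi(x_0)\|$ and $\bar r=h^{-1}\int_0^hr$. The Dirichlet form of the lazy chain at $\varphi$ is at least $\bar r^2/4$.

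For $u\in C_c^\infty$ let $k(t)=\E[\varphi(x_t)u(x_0)]$. By invariance of $\mu$,
\[
k'(t)=-\E[\varphi(x_t)\LL u],\qquad k''(t)=\E[\varphi(x_t)\LL^2u].
\]
Since $\LL u$ is odd in $v$, we have $k'(0)=0$ and $|k'(t)|\le r(t)\mathcal D(u)^{1/2}$. Also $k''(0)=\langle\varphi,\G u\rangle$ and $|k''(t)-k''(0)|\le r(t)\|\LL^2u\|$. Average the identity $tk''(0)=k'(t)-\int_0^t(k''(s)-k''(0))\,ds$ over $t\in[0,h]$. With Lemma~\ref{second} and $h\kappa\le1$, this gives
\[
\tfrac h2|\langle\varphi,\G u\rangle|\le\bar r\big(\mathcal D(u)^{1/2}+h\|\LL^2u\|\big)\le4\bar r\big(\mathcal D(u)+h^2\|\G u\|^2\big)^{1/2}.
\]
By Lemma~\ref{facts}(d), the outer inequality extends to $u=(I-h^2\G)^{-1}\varphi$. For this $u$ we have $J:=-\langle\varphi,\G u\rangle=\mathcal D(u)+h^2\|\G u\|^2$, so $\bar r^2\ge h^2J/64$. The spectral gap of $-\G$ is at least $1/(16\bar\nu)$, so the spectral theorem gives $J\ge\|\varphi\|^2/(16\bar\nu+h^2)$. This proves the general claim.

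For the log barrier, $Dg[\eta]=-2A_x\T\Diag(A_x\eta)A_x$, so $\kappa=2$. The parameters of the Lewis metric are computed in Section~\ref{lewis}.
\end{proof}

\section{Convergence rate of discretized RHMC}

\subsection{Derivatives and local steps}\label{local}
For the log-barrier metric define
\[
P=A_xg^{-1}A_x\T,\quad\sigma=\diag P,\quad a=A_xg^{-1}\alpha,\quad\theta=P\xi^2,\quad\beta=\theta+P\sigma-a.
\]
Let $\Xi=\Diag(\xi)$ and let $P^{(2)}$ be the entrywise square of $P$. The matrix $P$ is an orthogonal projection of rank $n$, and $\xi\sim\N(0,P)$ given $x$. We have $\nabla H_1=A_x\T(a-\sigma)$ and $\del_xH_2=A_x\T\xi^2$.

For a unit direction $(\eta,\eta')$, put $s=A_x\eta$, $S=\Diag(s)$ and $s'=A_xg^{-1}\eta'$. From $\del A_x=-SA_x$ we obtain, for any vector function $Y$,
\begin{equation}\label{der}
\begin{aligned}
\del P&=2PSP-SP-PS,&\del(PY)&=(2P-I)(s\,PY)+P(\del Y-sY),\\
\del\xi&=(2P-I)(s\xi)+s',&\del\beta&=(2P-I)(s\beta)+P\big(2\xi\,\del\xi+\del\sigma-s(\xi^2+\sigma)\big).
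\end{aligned}
\end{equation}
In particular, $\|\del\sigma\|_2\le\|\del P\|_F\le4$. Along the flow, $s=\xi$ and $s'=P\sigma-\theta-a$. Hence
\begin{equation}\label{flow}
\LL\xi=\beta-\xi^2,\qquad\LL\beta=-\xi\beta+P\big(4\xi\beta-3\xi^3+2P^{(2)}\xi-3\sigma\xi\big).
\end{equation}

For a step from $(x,v)$, put $z=A_x(y-x)/h$ and $\xi_*=\xi-\tau(a-P\sigma)=\xi+\tau\beta-\tau\theta$. For LM also put $u=A_xg(x)^{-1}\bar v$ and $u'=A_xg(y)^{-1}\bar v$, so that $2z=u+u'$. All these vectors lie in the range of $P$. The implicit equations become
\begin{equation}\label{implicit}
\text{IMM: }P\frac{z(1+2\tau z)}{(1+\tau z)^3}=\xi_*;\qquad\text{LM: }P(u+\tau u^2)=\xi_*,\quad P\frac{u'}{(1+\tau u+\tau u')^2}=u.
\end{equation}
Each has the form $P\varphi(X)=X_*$, where $\varphi$ acts entrywise, $\varphi(0)=0$, and $|\varphi_i'-1|\le1/2$ on the box $\|\tau X\|_\infty\le1/30$. In the last equation $u$ is fixed in this box. These statements also hold over $\mathbb C$. Thus $X\mapsto X-P\varphi(X)+X_*$ is a $\frac12$-contraction in $\ell_2$ on the part of the box in the range of $P$. We use three consequences.
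\begin{enumerate}
\item[(i)] There is at most one solution in the box.
\item[(ii)] Such a solution has $\frac12\|X\|_2\le\|X_*\|_2\le\frac32\|X\|_2$.
\item[(iii)] If $\hat X$ in the range of $P$ has residual of norm $\delta$, and its $2\delta$-neighborhood lies in the box, then there is a solution within $2\delta$ of $\hat X$.
\end{enumerate}
A step multiplies the slacks by $1+2\tau z=(1+\tau\xi^-)/(1-\tau\xi^+)$, where $\xi^-,\xi^+$ are the values of $\xi$ at its first and last nodes. For LM, $u=\xi^-$ and $u'=(1+2\tau z)\xi^+$. So a local step lies in the box, and it is unique by (i).

\subsection{One-step coupling}
Let $\lambda=Nh$, and let $\epsilon$ be a small absolute constant. Call $(x,v)$ \emph{regular} if $N$ local steps from it exist and $\lambda\|\xi\|_\infty\le\epsilon$ at all their nodes.

\begin{lem}\label{couple}
There is an absolute $\delta>0$ with the following property. Suppose $\lambda\le\epsilon$, $\|x'-x\|_x\le\delta\lambda$, and $(x,v)$ is regular with probability at least $0.99$ over $v$. Then the velocities at $x$ and $x'$ can be coupled so that, with probability at least $0.98$, both trajectories exist and end at the same position.
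\end{lem}
\begin{proof}
Take $g(x)=I$. Multiply velocities by $\lambda$ and divide time by $\lambda$. The Hamiltonian becomes $\lambda^2H_1+H_2$, and $\tau$ becomes $1/(2N)$. Write $X^+=\mathrm{id}+\tau X$ and $X^-=(\mathrm{id}-\tau X)^{-1}$, using the local inverse. An IMM step is $X_1^+X_2^+X_2^-X_1^+$, where $X_1,X_2$ are the Hamiltonian fields of the two summands. An LM step is $X_v^+X_x^-X_x^+X_v^-$, where $X_x,X_v$ are the position and velocity components of the full field.

Consider the region of points $(y,v)$ with $\|A_x(y-x)\|_\infty=O(\epsilon)$ and $\|\xi(y,v)\|_\infty=O(\epsilon)$. A regular trajectory evaluates its fields in this region, because each step changes the slacks by a factor $1+O(\epsilon/N)$. For $X_1$ only the position matters. The second derivatives are
\begin{gather*}
\nabla^2H_1=A_y\T(3\Diag(\sigma)-2P^{(2)})A_y,\qquad\del_{xx}H_2=A_y\T(4\Xi P\Xi-3\Xi^2)A_y,\\
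\del_x(\del_vH_2)=2g^{-1}A_y\T\Xi A_y,\qquad\del_{vv}H_2=g^{-1}.
\end{gather*}
In the region, each factor has operator norm $O(1)$ and, by \eqref{der}, directional derivatives of Frobenius norm $O(1)$. So the Jacobian of each of the $4N$ maps is $O(\tau)$-Lipschitz in Frobenius norm. For $2N$ of them it equals $I+\tau\left(\begin{smallmatrix}0&I\\0&0\end{smallmatrix}\right)+O(\tau\epsilon)$, and for the others it equals $I+O(\tau\epsilon)$.

Move a regular starting point by at most $3\epsilon$. By induction over the maps, using the contraction principle for the inverses, all intermediate points move by $O(\epsilon)$. By \eqref{der}, the evaluation points stay in a region of the same form, and the steps stay local. Thus the $N$-step map is defined on this ball. Its Jacobian is $\left(\begin{smallmatrix}I&I\\0&I\end{smallmatrix}\right)+O(\epsilon)$ and is $O(1)$-Lipschitz in Frobenius norm.

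Return to unscaled velocities. Let $\Psi(x,v)$ be the final position, and let $G$ be the set of regular velocities at $x$. If $\operatorname{dist}(v,G)<1$, the contraction principle gives a unique $\Theta(v)$ in the unit ball with $\Psi(x',v+\Theta(v))=\Psi(x,v)$. It satisfies $\|\Theta\|_2\le4\delta$ and
\[
\|D\Theta\|_F=\|D_v\Psi(x',v+\Theta)^{-1}D_v\Psi(x,v)-I\|_F=O(\delta).
\]
Multiply $\Theta$ by $(1-\operatorname{dist}(v,G))_+$. The result, still called $\Theta$, is Lipschitz on $\R^n$, is unchanged on $G$, and has $\|\Theta\|_2,\|D\Theta\|_F=O(\delta)$. In particular $\mathrm{id}+\Theta$ is a bijection. For $v\sim\N(0,I)$, the relative entropy of the law of $v+\Theta(v)$ with respect to $\N(0,I)$ is
\[
\E\big[v\T\Theta+\tfrac12\|\Theta\|_2^2-\log\det(I+D\Theta)\big]=O(\delta^2).
\]
Here we used $\E v\T\Theta=\E\tr D\Theta$ and $|\tr Z-\log\det(I+Z)|\le\|Z\|_F^2$ for $\|Z\|_{\rm op}\le1/4$. Finally, $\|g(x')-I\|_F=O(\delta)$, so $\N(0,g(x'))$ also has relative entropy $O(\delta^2)$. Pinsker's inequality finishes the proof.
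\end{proof}

\section{Numerical integrators}

\subsection{Estimates in equilibrium}
The next lemma holds for both metrics. It is an $L^q$ form of the classical Bogoliubov inequality \cite{Mermin}.

\begin{lem}\label{bog}
Let $F$ be smooth, and suppose $\|\del F\|$, $\LL F$ and $\|\del\LL F\|$ have finite moments of all orders under $\mu$. For real $q\ge2$,
\[
\|\LL F\|_{L^q}^2\le q\,\big\|\,\|\del F\|\,\|\del\LL F\|\,\big\|_{L^{q/2}}.
\]
\end{lem}
\begin{proof}
Hamiltonian fields are divergence free, so $\E[G\,\LL F]=\E\{F,G\}$ for compactly supported $C^1$ functions $G$. The sum of $H_2$ and the log barrier is proper, and its gradient has finite moments. Cutting off at its level sets extends the identity to $G=|\LL F|^{q-2}\LL F$. Thus
\[
\E|\LL F|^q=(q-1)\E\big[|\LL F|^{q-2}\{F,\LL F\}\big].
\]
Apply H\"older's inequality and $|\{F,G\}|\le\|\del F\|\|\del G\|$.
\end{proof}

Write $Z\prec B$ if $\|Z\|_{L^q(\mu)}\le q^CB$ for all $q\ge2+\log m$. This relation respects sums, products, and maxima over $m$ variables with a common bound. For $L\ge2+\log m$, it implies $|Z|\le L^{O(1)}B$ with probability at least $1-e^{-L}$.

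Until Section~\ref{lewis} we use the log-barrier metric. Call a function $Y(x,v)\in\R^m$ \emph{tame} if
\[
\|Y\|_\infty\prec1,\qquad\|Y\|_2\prec\sqrt n,\qquad\|\del Y\|_2\prec1.
\]
A \emph{trace form} is a fixed linear combination of traces of products of at least two matrices, each equal to $P$ or to $\Diag(Y)$ with $Y$ tame. The words odd and even refer to the variable $v$.

\begin{lem}\label{tame}
\begin{enumerate}
\item[(a)] The vectors $\xi$, $\sigma$ and $\beta$ are tame, and $\|a\|_2\prec\sqrt n$.
\item[(b)] Sums and products of tame vectors are tame. If $Y$ is tame, so is $P^{(2)}Y$. If moreover $\E[Y\,|\,x]=0$, for instance if $Y$ is odd, then $PY$ is tame.
\item[(c)] A trace form $F$ has $\|\del F\|\prec\sqrt n$. If $F$ is odd, then $F\prec\sqrt n$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) For $\xi$ and $\sigma$, use Gaussian moments and \eqref{der}. Put $R=1+\|\xi\|_\infty$. Since $|s_i|,|s_i'|\le\sqrt{\sigma_i}$ and $|(PY)_i|\le\sqrt{\sigma_i}\|Y\|_2$, equations \eqref{der} and \eqref{flow} give
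\[
\|\del\xi_i\|\lesssim\sqrt{\sigma_i}R,\qquad\|\del\LL\xi_i\|\lesssim\sqrt{\sigma_i}\big(\|\LL\xi\|_\infty+R^2\big).
\]
Let $B$ be the $L^q$ norm of $\|\LL\xi\|_\infty$. It is finite because $a$ is bounded on $\M$. Lemma~\ref{bog} gives
\[
\|\LL\xi_i\|_{L^q}^2\lesssim\sigma_iq^{3/2}(B+q).
\]
As $m^{1/q}\le e$, we get $B^2\lesssim q^{3/2}(B+q)$. Hence $B\lesssim q^{3/2}$ and $\LL\xi_i\prec\sqrt{\sigma_i}$. Since $\sum_i\sigma_i=n$, this bounds both norms of $\beta=\LL\xi+\xi^2$. Then \eqref{der} bounds $\del\beta$, and $a=\theta+P\sigma-\beta$ gives the last claim.

(b) Use the product rule and $P^{(2)}Y=\diag(P\Diag(Y)P)$. The matrix $P^{(2)}$ is a contraction in $\ell_2$ and in $\ell_\infty$. If $\E[Y\,|\,x]=0$, each $(PY)_i$ is conditionally centered and its $v$-gradient is $\prec1$. Lemma~\ref{facts}(c) gives $\|PY\|_\infty\prec1$, and then \eqref{der} bounds $\del(PY)$.

(c) Each factor has operator norm $\prec1$, Frobenius norm $\prec\sqrt n$, and derivative of Frobenius norm $\prec1$. This gives the first claim, and Lemma~\ref{facts}(c) gives the second.
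\end{proof}

The vectors $\theta$ and $a$ need not be tame. The next two subsections prove the following estimate. In them, $\tO$ hides a fixed power of $L$, and errors of vectors are measured in $\ell_2$.

\begin{prop}\label{step}
Let $L\ge2+\log m$ and $h^3n_*\le L^{-C}$. Outside a set of $\mu$-measure $O(e^{-L})$, the local step exists, $\|\xi\|_\infty=\tO(1+h\sqrt{n_*})$ at its nodes, and $|\Delta|=\tO(h^3n_*)$. For LM, moreover,
\begin{equation}\label{lead}
\Delta=-2\tau^3\xi\T a^2+\tO(h^3\sqrt n+h^4n^{4/3}).
\end{equation}
\end{prop}

The proof uses a bounded number of relations $Z\prec B$. We fix $(x,v)$ at which all the corresponding bounds $|Z|=\tO(B)$ hold, and take $g(x)=I$.

\subsection{Implicit midpoint method}
We allow both signs of $\tau$, with $|\tau|\le\tau_*=n^{-1/6}L^{-C}$.

\paragraph{Solving the implicit equation.}
Put
\[
z_2=2P(\xi\beta),\quad z_3=P(\beta^2+2\xi z_2-2\xi^4),\quad\hat z=\xi+\tau\beta+\tau^2z_2,\quad\hat B=\beta+\tau z_2+\tau^2z_3.
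\]
The vector $z_2$ is tame, and $\|z_3\|_2=\tO(\sqrt n)$. In \eqref{implicit} we have $\varphi(z)=z-\tau z^2+2\tau^3z^4+O(\tau^4|z|^5)$, so $\hat z$ has residual $\tO(|\tau|^3\sqrt n)$. By (iii) there is a solution $z$ within that distance. Hence $\|z\|_\infty=\tO(1)$, the step is local, and its node satisfies the claimed bound. The equation reads
\[
z=\xi+\tau\beta+\tau P(z^2-\xi^2)-2\tau^3Pz^4+\tO(\tau^4\sqrt n).
\]
Substituting $\hat z$ on the right shows that $B:=(z-\xi)/\tau$ satisfies
\begin{equation}\label{approx}
\|z-\hat z\|_2+\|B-\hat B\|_2=\tO(|\tau|^3\sqrt n).
\end{equation}

\paragraph{A formula for the energy error.}
Let $\eta=(y-x)/h$ and $u=z/(1+\tau z)$. Define
\begin{gather*}
g_t=A_x\T\Diag(1+tz)^{-2}A_x,\qquad\ell(t)=\tfrac12\log\det g_t,\qquad Q=A_xg_{2\tau}^{-1}A_x\T,\\
\tau^2\rho=\frac{2z}{(1+\tau z)^2}-z-\frac z{(1+2\tau z)^2}+\tau\Big(\frac{\diag Q}{(1+2\tau z)^3}-\sigma\Big).
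\end{gather*}
The equations of the step give
\begin{gather*}
g(x)\eta-v=\tau A_x\T B,\qquad v'-g(y)\eta=\tau A_x\T(B+\tau\rho),\\
v'-v=-\tau\nabla H_1(x)-\tau\nabla H_1(y)-2\tau A_{\bar x}\T u^2.
\end{gather*}
Apply $H_2=v\T\eta-\frac12\eta\T g\eta+\frac12\|v-g\eta\|_{g^{-1}}^2$ at both ends. We obtain $\Delta=\mathcal E(\tau,z,B)$, where
\begin{equation}\label{energy}
\begin{aligned}
\mathcal E={}&\ell(2\tau)-\ell(0)-\tau\big(\ell'(0)+\ell'(2\tau)\big)+2\tau\sum_iu_i^3\big((1-\tau^2u_i^2)^{-2}-1\big)\\
&+\tfrac12\tau^2\big[(B+\tau\rho)\T Q(B+\tau\rho)-B\T PB\big].
\end{aligned}
\end{equation}

\paragraph{Expansion to sixth order.}
Regard $\tau,z,B$ as independent complex variables with $\|z\|_\infty\le R$, $\|z\|_2,\|B\|_2\le R\sqrt n$ and $|\tau|\le1/(100R)$, for a suitable $R=L^{O(1)}$. On this domain $\|Q\|_{\rm op}\le2$ and $|Q_{ii}|\le2\sigma_i$, and
\[
D_zQ[s]=4\tau Q\Diag\big(s/(1+2\tau z)^3\big)Q.
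\]
The expression $\tau^2\rho$ vanishes to second order at $\tau=0$. The Schwarz lemma gives $\|\rho\|_2=\tO(\sqrt n)$ and $\|D_z\rho\|_{\rm op}=\tO(1)$. At $\tau=0$ and $z=\xi$, the value of $\rho$ is the odd tame vector
\[
\rho_0=4P^{(2)}\xi-6\sigma\xi-6\xi^3.
\]
Each line of \eqref{energy} vanishes to third order at $\tau=0$. So $|\mathcal E|=\tO(|\tau|^3n)$, and the $z$-gradient of the first line is $\tO(|\tau|^3\sqrt n)$. Differentiating the second line directly gives
\[
\|\nabla_{z,B}\mathcal E\|_2=\tO\big(|\tau|^3(\sqrt n+\|V\|_4^2)\big),\qquad V=Q(B+\tau\rho).
\]
Now let $|\tau|\le\tau_*$. We have $Q=P+4\tau P\Diag(z)P+\tO(\tau^2)$ in operator norm. On the segment from $(\hat z,\hat B)$ to the true $(z,B)$, therefore,
\[
V=\beta+\tau\big(z_2+P\rho_0+4P(\xi\beta)\big)+\tO(\tau^2\sqrt n).
\]
The displayed vectors are tame and $\tau^2\sqrt n\le n^{1/6}$, so $\|V\|_4=\tO(n^{1/4})$. By \eqref{approx}, $\Delta=\mathcal E(\tau,\hat z,\hat B)+\tO(\tau^6n)$. The main term is holomorphic in $\tau$ and is $\tO(n)$ on a disc of radius $L^{-O(1)}$. Cauchy's estimate gives
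\begin{equation}\label{six}
\Delta=\tau^3D_3+\tau^4D_4+\tau^5D_5+\tO(\tau^6n).
\end{equation}
Since this holds as $\tau\to0$, the $D_k(x,v)$ are the Taylor coefficients of $\Delta$.

\paragraph{The coefficients.}
For $z=\xi$,
\begin{equation}\label{ell}
\ell'''(0)=-12\tr(P\Xi^3)+18\tr(P\Xi P\Xi^2)-8\tr\big((P\Xi)^3\big).
\end{equation}
From \eqref{energy},
\begin{equation}\label{D3}
D_3=-\tfrac23\ell'''(0)+4\sum_i\xi_i^5+2\xi\T\beta^2+\beta\T\rho_0.
\end{equation}
This is an odd trace form in $P$, $\xi$ and $\beta$, so $D_3\prec\sqrt n$. By \eqref{flow} and Lemma~\ref{tame}(b), $\LL\xi$ and $\LL\beta$ are tame. Hence $\LL D_3$ is also a trace form, and Lemma~\ref{bog} gives $\LL D_3\prec\sqrt n$. The step of size $-h$ undoes the step of size $h$, so $\Delta_\tau(x,v)=-\Delta_{-\tau}(y,v')$. Comparing coefficients of $\tau^4$ gives $D_4=2\LL D_3-D_4$. Thus $D_4=\LL D_3\prec\sqrt n$.

By \eqref{exp}, outside a set of measure $2e^{-L}$ we have $\Delta\ge-L$ at both $\tau=\tau_*$ and $\tau=-\tau_*$. At these two values, all terms of \eqref{six} other than $\tau^5D_5$ are $\tO(1)$. Therefore $|D_5|=\tO(\tau_*^{-5})=\tO(n^{5/6})$. For $|\tau|\le\tau_*$, every term of \eqref{six} is now $\tO(|\tau|^3\sqrt n)$. This proves Proposition~\ref{step} for IMM.

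\subsection{Generalized Leapfrog method}
We allow complex $\tau$ with $|\tau|\le n^{-1/3}L^{-C}$.

\paragraph{Solving the implicit equations.}
Put $\delta=|\tau|^2\sqrt n+|\tau|^3n$, so that $\delta\lesssim\min(1,|\tau|\sqrt n)$. We claim that \eqref{implicit} has solutions
\begin{equation}\label{uu}
u=\xi+\tau\beta-2\tau\theta+\tO(\delta),\qquad u'=\xi+\tau\beta+2\tau\theta+\tO(\delta).
\end{equation}
Call the main terms $\hat u,\hat u'$. They lie well inside the box, since $\|\theta\|_2=\tO(\sqrt n)$. The residual of $\hat u$ is $\tau P(\hat u^2-\xi^2)=\tO(\delta)$, so (iii) gives $u$. Next, $u+\hat u'$ has entries $\tO(1)$, and $\hat u'(u+\hat u')=2\xi^2+\tO(|\tau|\sqrt n)$. The residual of $\hat u'$ is therefore $\hat u'-4\tau\theta-u+\tO(\delta)=\tO(\delta)$, and (iii) gives $u'$.

It follows that $\|z\|_\infty=\tO(1)$ and $\|u\|_\infty,\|u'\|_\infty=\tO(1+|\tau|\sqrt n)$. For real $\tau$, the step is local and its nodes satisfy the claimed bound. By uniqueness and the implicit function theorem, the solutions are holomorphic in $\tau$.

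\paragraph{The energy error.}
Let $\eta=(y-x)/h$, $k(t)=H(x+t\eta,\bar v)$, $G_0=\del_xH(x,\bar v)$ and $G_1=\del_xH(y,\bar v)$. Since $H$ is quadratic in the velocity,
\begin{equation}\label{LMenergy}
\begin{aligned}
\Delta={}&k(2\tau)-k(0)-\tau\big(k'(0)+k'(2\tau)\big)-\tfrac12\tau(G_1-G_0)\T\big(g(y)^{-1}-I\big)\bar v\\
&+\tfrac12\tau^2\big(G_1\T g(y)^{-1}G_1-G_0\T G_0\big).
\end{aligned}
\end{equation}
Up to an affine function, $k$ is $\tO(n)$ on a disc of radius $L^{-O(1)}$. Its trapezoid error is thus $\tO(|\tau|^3n)$. Further,
\[
G_0=A_x\T(a-\sigma+u^2),\qquad G_1=A_x\T\Big(a+\frac{u'^2-\diag Q}{(1+2\tau z)^3}\Big).
\]
By \eqref{uu}, $u^2$ and $u'^2$ have norm $\tO(\sqrt n+|\tau|^2n)=\tO(\sqrt n)$, and $u'^2-u^2=2z(u'-u)=\tO(|\tau|\sqrt n)$. So $G_0=\tO(\sqrt n)$ and $G_1-G_0=\tO(|\tau|\sqrt n)$. Since $\|g(y)^{-1}-I\|_{\rm op}=\tO(|\tau|)$, we conclude that $|\Delta|=\tO(|\tau|^3n)$. Cauchy's estimate then gives $\Delta=\tau^3D+\tO(|\tau|^4n^{4/3})$ on the disc of half the radius.

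\paragraph{The leading coefficient.}
At $\tau=0$ we have $A_xG_0=2\theta-\beta$. The derivatives of $g^{-1}$ and $\del_xH$ in the direction $\eta$ are $2A_x\T\Xi A_x$ and $A_x\T(4\xi\theta+Z)$, where $Z=3\sigma\xi-3\xi^3-2P^{(2)}\xi$. Also
\[
k'''(0)=\ell'''(0)+12\sum_i\xi_i^5-36\theta\T\xi^3+24\xi\T\theta^2.
\]
Equation \eqref{LMenergy} gives
\[
D=-\tfrac23k'''(0)-4\theta\T(4\xi\theta+Z)+2(2\theta-\beta)\T(4\xi\theta+Z)+2\xi\T(2\theta-\beta)^2.
\]
The terms quadratic in $\theta$ add up to $-8\xi\T\theta^2$. Each term linear in $\theta$ has the form $\theta\T Y=(\xi^2)\T PY$ with $Y$ odd and tame, so it is an odd trace form. So are the remaining terms. Finally, $2\theta-a=\beta+P(\xi^2-\sigma)$ is even and tame by Lemma~\ref{tame}(b). The same reasoning then shows that $4\xi\T\theta^2-\xi\T a^2$ is an odd trace form. Hence $D+2\xi\T a^2\prec\sqrt n$. This proves \eqref{lead} and completes Proposition~\ref{step}.

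\subsection{Taylor method for the Lewis metric}\label{lewis}

\paragraph{The metric.}
We use the mixed-norm calculus of Lee and Sidford \cite{LS19}, extended to complex row scalings. For $\phi\in\R^m$, let $g=A\T\Diag(e^{2\phi})A$, and let $w$ be the leverage scores of $\Diag(e^\phi)A$. Define
\[
U=\Diag(e^\phi w^{-1/2})A,\qquad\Pi=(Ug^{-1}U\T)^{(2)}W,\qquad M=I-\gamma(I-\Pi).
\]
The Lewis metric corresponds to $e^\phi=w^{\gamma/2}/(Ax-b)$, and then $A_x=W^{1/p}U$. In this way all these matrices, including $A_x$, are functions of $\phi$.

Fix a base point with $g=I$. Put $\|z\|_w^2=\sum_iw_i|z_i|^2$ and $\|z\|_*=\max(\|z\|_w,\|z\|_\infty)$. The rows of $U$ are unit vectors and $U\T WU=I$, so $\|A_x\eta\|_*\le\|U\eta\|_*\le\|\eta\|_2$. The maps $\mathsf Sz=U\T W\Diag(z)U$ and $\mathsf RX=\diag(UXU\T)$ are adjoint, and $\Pi=\mathsf R\mathsf S$ is a stochastic matrix. Thus $0\preceq\Pi\preceq I$ on $\ell_2(w)$, $M\mathbf1=\mathbf1$, and
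\[
\|\mathsf Sz\|_F\le\|z\|_w,\quad\|\mathsf Sz\|_{\rm op}\le\|z\|_\infty,\quad\|\mathsf RX\|_*\le\|X\|_F,\quad\|\mathsf RX\|_\infty\le\|X\|_{\rm op}.
\]
Let $\epsilon=c/p$, and let primes denote values at $\phi+\delta$, where $\delta\in\mathbb C^m$ and $\|\delta\|_\infty\le\epsilon$. Norms are still those of the base point. Then
\[
g'=\mathsf S(e^{2\delta}),\qquad\frac{w'}w=e^{2\delta}\mathsf R(g'^{-1}),\qquad\Pi'z=\frac{\mathsf R\big(g'^{-1}\mathsf S(e^{2\delta}z)g'^{-1}\big)}{\mathsf R(g'^{-1})}.
\]
So $g'=I+O(\epsilon)$ and $w'/w=1+O(\epsilon)$. The product rule gives
\begin{equation}\label{Pi}
\|(\Pi'-\Pi)z\|_*\lesssim\epsilon\|z\|_w,\qquad\|D_\phi\Pi'[s]z\|_*\lesssim\|s\|_w\|z\|_\infty.
\end{equation}
For small $c$, the operator $\gamma(I-\Pi')$ has norm at most $1-1/p$ on $\ell_2(w)$. Also $\|\Pi'z\|_\infty\le2\|z\|_w$ and $\frac2pz=M'z-\gamma\Pi'z$. Therefore
\begin{equation}\label{Minv}
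\|M'^{-1}z\|_*\lesssim p^2\|z\|_*.
\end{equation}

Differentiating the leverage scores gives $\del\log w=2(I-\Pi)\del\phi$. The Lewis relation then gives $\del\phi=-M^{-1}A_x\eta$, so $\|\del\phi\|_*\lesssim p^2$. Since $Dg[\eta]=2\mathsf S(\del\phi)$, the first condition in \eqref{ssc} holds with $\kappa=O(p^2)$. So does the second, because
\[
\sum_k\|Dg[e_k]\eta\|_2^2\le4\sum_iw_i(U\eta)_i^2\|\nabla\phi_i\|_2^2\lesssim p^4\|\eta\|_2^2.
\]
Finally, $\sum_iw_i^\gamma\le n^\gamma m^{2/p}\le en$, so we may take $\bar\nu=en$. This completes the proof of Theorem~\ref{ideal}.

\paragraph{The linearized flow.}
Put $\chi=Ug^{-1}v$ and $r=M^{-1}\chi^2$. Hamilton's equations are
\begin{equation}\label{ode}
\dot x=g^{-1}v,\qquad\dot v=-\alpha+A_x\T W(\mathbf1-r),\qquad\dot\phi=-M^{-1}A_x\dot x.
\end{equation}
In a direction $(\eta,\eta')$, with $\del\phi$ and $\del\log w$ as above,
\begin{align*}
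\del\dot x&=g^{-1}\big(\eta'-2U\T W(\chi\,\del\phi)\big),&\del\chi&=\chi\,(\Pi\del\phi)+U\del\dot x,\\
\del r&=M^{-1}\big(2\chi\,\del\chi-\gamma D_\phi\Pi[\del\phi]r\big),&\del\dot v&=A_x\T W\big((\mathbf1-r)(\del\log w-A_x\eta)-\del r\big).
\end{align*}
These formulas depend on $(x,v)$ only through $Y=(\phi,\chi,r)\in\R^{3m}$. They define matrices $\mathcal A(Y)$ and $\mathcal B(Y)$ that send $(\eta,\eta')$ to $\del(\dot x,\dot v)$ and to $\del Y$. Both are holomorphic on the $\ell_\infty$ ball of radius $\epsilon$ about $Y$. By \eqref{Pi} and \eqref{Minv}, on this ball
\[
\|\mathcal A\|_{2\to2},\ \|\mathcal B\|_{2\to\infty}\le\Gamma:=Cp^4\big(1+\|\chi\|_\infty^2+\|r\|_\infty\big).
\]
Given $x$, each $\chi_i$ is standard Gaussian. Each $r_i$ has conditional mean $1$ and $v$-gradient $O(p^2\|\chi\|_\infty)$. Lemma~\ref{facts}(c) gives $\Gamma\prec1$.

We also have $g\preceq A_x\T A_x\preceq mg$. The bound on $a$ in Lemma~\ref{tame}(a) concerns only $x\sim\pi$, so it gives $\|\alpha\|_{g^{-1}}\prec m$. By \eqref{ode}, $\|\del H\|\prec m$.

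\begin{lem}\label{remainder}
Let $K\ge C\log m$ and $h\le K^{-C_1}$. With probability at least $1-e^{-K/3}$ over $(x,v)\sim\mu$, we have $\|A_{x_t}(\hat x_t-x_t)\|_2\le e^{-K/3}$ for all $t\in[0,h]$.
\end{lem}
\begin{proof}
Let $Y_k=\LL^kY/k!$, and define
\[
\varrho=\max\Big\{\Gamma,\ \max_{1\le k\le K}\big(K\|Y_k\|_\infty/\epsilon\big)^{1/k}\Big\}.
\]
The Jacobian $J(t)=DF_t$ solves $\dot J=\mathcal A(Y\circ F_t)J$, and the derivative of $Y\circ F_t$ is $\mathcal B(Y\circ F_t)J$. Replace $Y\circ F_t$ in the arguments of $\mathcal A$ and $\mathcal B$ by $\sum_{k\le K}Y_kt^k$. This leaves all Taylor coefficients up to order $K$ unchanged. For complex $|t|\le1/\varrho$, the polynomial stays in the ball of radius $\epsilon$, so the modified $J$ has norm at most $e$ by Gr\"onwall's inequality. Cauchy's estimate gives
\begin{equation}\label{cauchy}
\|\del Y_k\|_\infty\le e\Gamma\varrho^k\quad(0\le k\le K),\qquad\|\LL^{K+1}x\|_x\le eK!\,\varrho^K\|\del H\|.
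\end{equation}
For the second bound we used $(\dot x_t,\dot v_t)=J(t)(\dot x_0,\dot v_0)$.

Since $\|Y_k\|_\infty\le\|\del Y_{k-1}\|_\infty\|\del H\|$, we get $\varrho\le\Gamma\max(1,eK\|\del H\|/\epsilon)$. So $\varrho$ has finite moments. Let $q=2K\log(6mK)$ and $R=\|\varrho\|_{L^q}$. Apply Lemma~\ref{bog}, with exponent $q/k$, to the $i$-th entry of $Y_{k-1}$. By \eqref{cauchy} and H\"older's inequality,
\[
\|Y_{k,i}\|_{L^{q/k}}^2\le e^2q\,\|\Gamma^2\varrho^{2k-1}\|_{L^{q/(2k)}}\le e^2q\,\|\Gamma^2\|_{L^q}R^{2k-1}.
\]
Put $R_0=e^2qK^2\epsilon^{-2}\|\Gamma^2\|_{L^q}=K^{O(1)}$. The definition of $\varrho$ now gives
\[
R^q\le\E\Gamma^q+3m\sum_{k=1}^K(R_0/R)^{q/(2k)}R^q.
\]
If $R\ge eR_0$, the last term is at most $R^q/2$, and so $R\le2\|\Gamma\|_{L^q}$. In either case $R\le K^{O(1)}$. Choose $C_1$ so that $hR\le1/e$.

By stationarity and Minkowski's inequality, $\int_0^h\varrho\circ F_s\,ds\le1$ with probability at least $1-e^{-q}$. Since $\|\dot\phi\|_\infty\le\varrho$, the local norms along the curve then agree within a factor $e$. On this event, Taylor's formula with integral remainder and \eqref{cauchy} give
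\[
\sup_{t\le h}\|A_{x_t}(\hat x_t-x_t)\|_2\le e^2\sqrt m\int_0^h\big((h\varrho)^K\|\del H\|\big)\circ F_s\,ds.
\]
By stationarity and Cauchy--Schwarz, the right side has mean at most $e^{-K}m^{O(1)}$. Markov's inequality finishes the proof.
\end{proof}

\section{Convergence rate of RHMC in polytopes}

\subsection{Upper bounds}

\begin{proof}[Proof of Theorem~\ref{upper}]
Apply Proposition~\ref{step} with a large constant multiple $L'$ of $L$, and let $E$ be its exceptional set. Up to the first visit to $E$, a trajectory of at most $N$ steps changes the energy by $\tO(Nh^3n_*)\le0.01$. The $j$-step map is injective and preserves volume. So, starting from $\mu$, the first visit occurs at step $j$ with probability at most $e^{0.01}\mu(E)$. A trajectory that avoids $E$ is regular, because
\[
Nh(1+h\sqrt{n_*})=Nh+\sqrt{Nh\cdot Nh^3n_*}\le2L^{-C}.
\]
Call $x$ \emph{good} if, with conditional probability at least $0.99$, the trajectory is regular and its energy error is at most $0.01$. By Markov's inequality, the other points have measure $O(Ne^{-L'})$. Put $s=\varepsilon/(2\Lambda)$ and $\Phi=\delta\lambda\psi/2$, with $\delta$ from Lemma~\ref{couple}. Since $N\le1/h$, we can choose $L'$ so that this measure is at most $\Phi s/16$.

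Let $\mathcal P_x$ be the non-lazy kernel. A good point has rejection probability at most $0.02$. If $d_g(x,x')\le\delta\lambda/2$, then $\|x-x'\|_x\le\delta\lambda$ by self-concordance. For two such good points, Lemma~\ref{couple} gives $\dtv(\mathcal P_x,\mathcal P_{x'})\le0.1$.

Let $s<\pi(S)\le1/2$. Let $S_1\subset S$ and $S_2\subset S^c$ consist of the good points that cross to the other side with probability less than $0.4$, and let $S_3$ be the rest. Then $d_g(S_1,S_2)\ge\delta\lambda/2$. If $\pi(S_1)\ge\pi(S)/2$ and $\pi(S_2)\ge\pi(S^c)/2$, then \eqref{iso} gives $\pi(S_3)\ge\Phi\pi(S)/8$. Otherwise $\pi(S_3)\ge\pi(S)/2$. By reversibility,
\[
\int_S\mathcal P_x(S^c)\,d\pi\ge0.2\big(\pi(S_3)-\Phi s/16\big)\ge\Phi\pi(S)/80.
\]
Lemma~\ref{facts}(b) gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{taylor}]
Consider the reference chain that uses $x_t$ in place of $\hat x_t$. Both parts of its iteration preserve $\pi$, so all its laws are $\Lambda$-warm. By Theorem~\ref{ideal}, the first part contracts the $L^2(\pi)$ distance of the density from $1$ by a factor $1-ch^2/n$. The second part does not increase it. So the reference chain is within $\varepsilon/2$ of $\pi$ after $T=O(nh^{-2}\log(\Lambda/\varepsilon))$ iterations.

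Put $\delta=e^{-K/6}$. Write the Dikin proposal as $y+\delta(A_y\T A_y)^{-1/2}\zeta$, with $\zeta$ standard Gaussian. When $\delta\|\zeta\|_2\le1/2$, self-concordance bounds the absolute logarithm of its Metropolis ratio by $C\delta\|\zeta\|_2(\|a\|_2+n+\|\zeta\|_2^2)$. The rejection probability is therefore $O(\delta\sqrt n(\|a\|_2+n))$. Proposals from two points at log-barrier distance $O(\delta^2)$ differ by $O(\delta)$ in total variation. By Lemmas~\ref{remainder} and~\ref{tame}(a), we can couple the two chains so that they separate with probability at most $\Lambda\delta m^{O(1)}$ per iteration. For large $C_2$, the sum over $T$ iterations is at most $\varepsilon/4$.

It remains to implement an iteration. Lewis weights can be computed to relative error $\delta'$ with $\mathrm{poly}(p,\log(m/\delta'))$ leverage-score computations \cite{FLPS}. Replace $M^{-1}$ in \eqref{ode} by the first $j$ terms of $\sum_i\gamma^i(I-\Pi)^i$. The estimates preceding \eqref{Minv} bound the error in the norm $\|\cdot\|_*$ by $O(p^2j(1-1/p)^j)$, uniformly on the complex ball. So $j=O(p\log(p/\delta'))$ terms give error $\delta'$. Forming $g$, inverting it, computing $w$, and applying $\Pi$ to a vector each cost $O(mn^{\omega-1})$. The Taylor coefficients of the modified system are obtained by $K$ Picard iterations in power series truncated at degree $K$. This multiplies the cost by $K^{O(1)}$.

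Outside an event of probability $\Lambda m^{O(1)}e^{-K}$ per iteration, $\|v\|_{g^{-1}}$ and $\|\alpha\|_{g^{-1}}$ are at most $e^K$. The field \eqref{ode} is then bounded by $e^{O(K)}$ on a complex ball of radius $\epsilon$. The exact and modified solutions thus differ by $\delta'e^{O(K)}$ on a disc of radius $e^{-O(K)}$. By Cauchy's estimate, their Taylor polynomials differ by $\delta'e^{O(K^2)}$ on $[0,h]$. Drawing $v$ with the approximate metric costs $O(\delta'\sqrt n)$ in total variation. Taking $\log(1/\delta')=CK^2$ preserves the coupling above and gives the stated cost.
\end{proof}

\subsection{Lower bounds}
Let $N=1$ and $\mathsf a=\E_\mu e^{-\Delta/2}$. This bounds the mean acceptance probability from above. It is multiplicative over products of polytopes, since local steps act on each factor separately. By \eqref{exp},
\begin{equation}\label{aff}
\mathsf a\le1-\tfrac12\E\big(1-e^{-\Delta/2}\big)^2.
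\end{equation}

\begin{lem}\label{interval}
Consider the uniform distribution on an interval with two constraints. For each $h_0>0$, both integrators have $\mathsf a\le1-c(h_0)$ for $h\ge h_0$, with $c(h_0)>0$. For IMM, $\mathsf a\le1-c\min(h,1)^6$ for all $h$.
\end{lem}
\begin{proof}
By (ii), a local step requires $\|\xi_*\|_2\lesssim1/h$. Given $x$, this confines a standard Gaussian to an interval of length $O(1/h_0)$. So $\Delta=\infty$ with probability bounded below, and \eqref{aff} gives the first claim.

As $x$ tends to an endpoint with fixed normalized velocity $\zeta$, we have $P\to\Diag(1,0)$, $\xi\to(\zeta,0)$ and $\beta\to(\zeta^2+1,0)$. By \eqref{ell} and \eqref{D3}, $D_3\to-\frac83\zeta^3$. Thus $D_3$ is not identically zero, and $|\Delta|\asymp h^3$ on a fixed compact set of positive measure for all small $h$. Apply \eqref{aff}.
\end{proof}

\begin{lem}\label{gadget}
Consider the density proportional to $e^{-t\sqrt d}$ on
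\[
\M_d=\{(t,y)\in\R^{1+d}:0<t<1,\ 0<y_j<1+t/\sqrt d\}.
\]
There is an absolute $C_3$ such that, for $d\ge C$ and $h\le d^{-1/3}\log^{-C_3}d$, LM has $\mathsf a\le1-ch^6d^2$.
\end{lem}
\begin{proof}
The marginal density of $t$ is proportional to $(1+t/\sqrt d)^de^{-t\sqrt d}\in[e^{-1/2},1]$. So $t\in[1/8,1/4]$ with probability $\Omega(1)$. Fix such a point and put $y_j'=1+t/\sqrt d-y_j$. The Schur complement of the $y$-block of $g$ is
\[
S=t^{-2}+(1-t)^{-2}+\frac1d\sum_j\frac1{y_j^2+y_j'^2}=\Theta(1).
\]
The first two entries of $a$ are $\sqrt d/(St)$ and $-\sqrt d/(S(1-t))$. The others are $y_j/(S(y_j^2+y_j'^2))$ and $y_j'/(S(y_j^2+y_j'^2))$, which are positive. Hence $\sum_ia_i^3\gtrsim d^{3/2}$, while $\|a\|_2^2=d/S$.

Given the position, $\xi\T a^2$ is a centered Gaussian with standard deviation $\|Pa^2\|_2\ge a\T a^2/\|a\|_2\gtrsim d$. Apply \eqref{lead} with $L=C\log d$. For large $C_3$ its error term is $o(h^3d)$. So $|\Delta|\gtrsim h^3d$ with probability $\Omega(1)$, and \eqref{aff} applies.
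\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Take the product of the following factors:
\begin{itemize}
\item the uniform interval $-1<x_1<1$, with its two inequalities repeated, each at least $\lfloor m/4\rfloor$ times and $m-2(n-1)$ times in total;
\item for each $d=2,4,8,\dots\le n$, $\lfloor n/(8d\log_2n)\rfloor$ copies of $\M_d$, which use at most $n/4$ dimensions altogether;
\item ordinary uniform intervals in the remaining dimensions, of which there are at least $n/2$.
\end{itemize}
There are exactly $m$ inequalities. Start from $\pi_0=(1+x_1)\pi$, which is $2$-warm. Let $\mathcal Q$ be the Dirichlet form of the chain at the function $x_1$. By the spectral theorem, $\E_{\pi_T}x_1\ge1/3-T\mathcal Q$. So $\dtv(\pi_T,\pi)\ge1/12$ as long as $T\mathcal Q\le1/6$.

We have two bounds on $\mathcal Q$. First, $\mathcal Q\le2\mathsf a$. Second, on the first factor $g\gtrsim m$, and (ii) gives $\|z\|_2\le3(\|\xi\|_2+\tau)$. The displacement in $x_1$ is $h\|z\|_2/\sqrt g$, so $\mathcal Q\lesssim h^2/m$ for $h\le1$.

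Let $h_0$ be a small absolute constant. For $h\ge h_0$, Lemma~\ref{interval} gives $\mathsf a\le e^{-c(h_0)n/2}\le m^{-2}$ for both integrators. Assume from now on that $h<h_0$.

For IMM, if $h^6n\ge C\log m$, then Lemma~\ref{interval} gives $\mathsf a\le m^{-2}$. Otherwise the second bound gives $\mathcal Q\lesssim(\log m)^{1/3}/(mn^{1/3})$.

For LM, suppose $h^3n\ge\log^{3C_3+3}m$. Let $d$ be the largest power of two with $h\le d^{-1/3}\log^{-C_3}d$. It is large because $h<h_0$. Also $d\le h^{-3}\le n/\log^3m$ and $h^3d\gtrsim\log^{-3C_3}n$. The product contains $\Omega(n/(d\log n))$ copies of $\M_d$, so Lemma~\ref{gadget} gives
\[
\mathsf a\le\exp\big(-c(h^3n)(h^3d)/\log n\big)\le m^{-2}.
\]
For smaller $h$, the second bound gives $\mathcal Q\le(\log m)^C/(mn^{2/3})$. This proves the theorem.
\end{proof}

\appendix
\section{Lemmas}
We use the following published results.
\begin{lem}\label{facts}
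\begin{enumerate}
\item[(a)] \cite{LV07} If $x',x,y,y'$ lie in this order on a chord of $\M$ with endpoints $x',y'$, the cross-ratio distance is $d(x,y)=\frac{|x-y||x'-y'|}{|x'-x||y-y'|}$. For log-concave $\pi$ and any measurable partition of $\M$, $\pi(S_3)\ge d(S_1,S_2)\pi(S_1)\pi(S_2)$.
\item[(b)] \cite{LS93} Suppose a lazy reversible chain has stationary flow at least $\Phi\pi(S)$ out of every $S$ with $s<\pi(S)\le1/2$. From a $\Lambda$-warm start, $\dtv(\pi_T,\pi)\le\Lambda s+\Lambda(1-\Phi^2/2)^T$.
\item[(c)] \cite{Pis} Under the standard Gaussian measure, $\|F-\E F\|_{L^q}\le C\sqrt q\,\big\|\|\nabla F\|_2\big\|_{L^q}$ for smooth $F$ and $q\ge2$.
\item[(d)] If $(\M,g)$ is complete, the weighted Laplacian $\G$ of Section~\ref{secideal} is essentially self-adjoint on $C_c^\infty(\M)$ \cite{Gri}. Inequality \eqref{iso} gives a Cheeger constant of at least $\psi/2$, so by Cheeger's inequality $-\G$ has spectral gap at least $\psi^2/16$.
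\end{enumerate}
\end{lem}
\end{document}
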